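\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\hh}{\mathsf h}

\title{Limit shape of boxed plane partitions\\ in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give independent exponential costs to the lozenges of one type and study the tiling of least total cost. We prove a variational principle for this tiling and show that its surface tension is
$\bigl(\sqrt{(1-p_1)(1-p_2)}-\sqrt{p_1p_2}\bigr)^2$,
where $p_1,p_2$ are the densities of the two free types of lozenges.

For boxed plane partitions we find the limit shape in closed form. Its frozen boundary is the image of an ellipse under the distribution function of the semicircle law, applied to each coordinate. The proof rests on a shuffling step which is driven by the environment and preserves the uniform measure on real boxed plane partitions.
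\end{abstract}

\section*{Introduction}

Lozenge tilings of a hexagon with sides $a,b,c,a,b,c$ can be viewed as plane partitions, or stepped surfaces, in a box of size $a\times b\times c$. Select one of the three types of lozenges, and attach an independent exponential cost to every position that a lozenge of this type can occupy. The tiling of least total cost is called the \emph{ground state}. It is a random surface whose randomness comes entirely from the environment.

Without disorder, the macroscopic theory is classical. Cohn, Larsen and Propp \cite{CLP} found the limit shape of a uniformly random boxed plane partition and its arctic ellipse. Cohn, Kenyon and Propp \cite{CKP} proved a variational principle with an explicit surface tension for general domains.

Dimer models with independent random weights are standard models of elastic media with disorder. They have been studied numerically \cite{ZMS}, \cite{ZLH}, and closely related line lattices have been treated by the replica method \cite{EK}. Rigorous results are recent. The papers \cite{BPZ}, \cite{MT} treat random weights which are constant along lines. Duits and Van Peski \cite{DVP} found independent Gamma weights that are compatible with domino shuffling, and computed the free energy and the behavior of the turning points of the Aztec diamond. We know of no dimer model with independent weights whose surface tension or limit shape has been determined.

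The aim of this paper is to determine both for the model above. Theorem \ref{Th_var} states that the ground state in a large domain converges to the unique minimizer of $\int\sigma(\nabla \hh)$, where
\begin{equation*}
\sigma(p_1,p_2)=\Bigl(\sqrt{(1-p_1)(1-p_2)}-\sqrt{p_1p_2}\Bigr)^2 .
\end{equation*}
This is an analogue, for two-dimensional minimal surfaces in a random environment, of Rost's formula $(\sqrt x+\sqrt y)^2$ for last passage percolation \cite{Rost}. Theorem \ref{Th_hex} solves the variational problem for the hexagon in elementary functions.

The hexagon has a second reading. The costly lozenges occupy $ac$ cells of an $(a+b)\times(b+c)$ rectangle, and the remaining cells form $b$ disjoint monotone paths. So the ground state is the heaviest family of $b$ disjoint paths in exponential last passage percolation, known as the geodesic watermelon. Its total weight is given by Greene's theorem and the Laguerre ensemble \cite{J}, but these do not say where the paths are. Basu, Ganguly, Hammond and Hegde \cite{BGHH} found the scaling exponents of the watermelon. Theorem \ref{Th_hex} gives its shape when the number of paths is proportional to the size of the rectangle.

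Our starting point is the work of Borodin and Gorin \cite{BG}, who constructed Markov steps on boxed plane partitions that preserve the uniform measures. We use a different step with the same property. Place $k$ non-intersecting paths on a cylinder of circumference $n$. Their optimal costs, as functions of the endpoints, are encoded by a real plane partition with base $k\times(n-k)$. Adding one layer of the environment shuffles this plane partition, and the uniform measure is stationary. The energy per layer can then be read from one side of a \emph{uniformly} random plane partition. Thus the surface tension of the disordered model is computed from the arctic curve of the pure one.

Several ingredients have appeared elsewhere. For $k=1$ the stationarity is the Burke property of the strict-weak polymer \cite{CSS}, \cite{OO}; stationary measures for several continuum polymers on the line are given in \cite{BLD}. Our step is a form of the geometric $R$-matrix of Frieden \cite{Fr}, written through the difference equations of \cite{MOST}. The function $W$ below is the superpotential of Marsh and Rietsch \cite{MR}. The combinatorial $R$-matrix drives the randomized box-ball systems of \cite{KLO}, where the stationary law of a rectangular tableau plays a similar role, and a link between such systems and paths on a cylinder was proposed in \cite{LPS}. We prove directly what we need from this circle of ideas. The proof of the variational principle follows the general scheme of \cite{CKP}.

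The stationarity holds at every temperature, with Gamma weights. We evaluate the surface tension only at zero temperature, and we do not study fluctuations.

Section 1 defines the model and states the two main theorems. Section 2 constructs the shuffling step, and Section 3 uses it to compute the energy on a cylinder. Section 4 proves the variational principle, and Section 5 treats the hexagon.

\section{Basic model}

Call a real function $h$ on $\Z^2$ \emph{admissible} if the three numbers
\[
p_1=h(t+1,x)-h(t,x),\qquad p_2=h(t,x)-h(t,x-1),\qquad p_0=1-p_1-p_2
\]
are nonnegative at every point $(t,x)$. Integer-valued admissible functions are the height functions of lozenge tilings. They also encode families of non-intersecting paths, as in \cite{BG}. A \emph{flat step} $(1,0)$ leaves the point $(t,x)$ if $p_0=1$, an \emph{up step} $(1,1)$ leaves it if $p_1=1$, and the point is vacant if $p_2=1$.

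Let $\xi(t,x)$ be independent exponential variables of mean one. The energy of $h$ in a set $A\subset\R^2$ is
\[
H_A(h)=\sum_{(t,x)\in A\cap\Z^2}\xi(t,x)\,p_0(t,x).
\]
It is an affine function of $h$. If $h$ is admissible and $U$ is uniform on $[0,1)$, then $\lfloor h+U\rfloor$ is admissible, has mean $h$, and agrees with $h$ wherever $h$ is an integer. So a real admissible function can always be \emph{rounded} to a tiling of no larger energy.

Let $\mathcal T=\{p_1,p_2\ge0,\ p_1+p_2\le1\}$. A Lipschitz function on $\R^2$ is admissible if its gradient lies in $\mathcal T$ almost everywhere. Linear interpolation on the triangles cut out by the directions $(1,0)$, $(0,1)$, $(1,1)$ turns a discrete admissible function into a continuous one.

We often parametrize $\mathcal T$ by angles $\vartheta_1,\vartheta_2\ge0$ with $\vartheta_1+\vartheta_2\le\pi$:
\begin{equation}\label{angles}
p_i=\frac{1-\cos\vartheta_i}{2},\qquad \sigma=\frac{1+\cos(\vartheta_1+\vartheta_2)}2 .
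\end{equation}
In the interior of $\mathcal T$ we have
\[
\frac{\partial^2\sigma}{\partial p_1^2}=\frac{2\sin\vartheta_2}{\sin^3\vartheta_1},\qquad
\det\operatorname{Hess}\sigma=\Bigl(\frac{2\sin(\vartheta_1+\vartheta_2)}{\sin\vartheta_1\sin\vartheta_2}\Bigr)^2 .
\]
Hence $\sigma$ is convex on $\mathcal T$ and strictly convex in its interior.

Let $D$ be a bounded open polygon. Let $g_L$ be integer-valued admissible functions such that $L^{-1}g_L(L\,\cdot)$ converges locally uniformly to a function $g$. A \emph{tiling of $LD$} is an integer-valued admissible function equal to $g_L$ outside $LD$. Denote by $\mathcal A$ the set of admissible functions on $\R^2$ equal to $g$ outside $D$, and by $g^-$, $g^+$ its smallest and largest elements. We assume that the boundary values do not determine the height at any interior point:
\begin{equation}\label{nondeg}
g^-<g^+\quad\text{in } D .
\end{equation}

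\begin{theorem}\label{Th_var}
The functional $\int_D\sigma(\nabla f)$ has a unique minimizer $\hh$ in $\mathcal A$. Almost surely,
\[
\lim_{L\to\infty}L^{-2}\min_h H_{LD}(h)=\int_D\sigma(\nabla\hh),
\]
where the minimum is over tilings of $LD$. Moreover, almost surely, any tilings $h_L$ whose energies are within $o(L^2)$ of the minimum satisfy $L^{-1}h_L(L\,\cdot)\to\hh$ uniformly on $D$.
\end{theorem}

There are only $e^{O(L^2)}$ tilings. So $\hh$ is also the limit shape of the Gibbs measures proportional to $e^{-\beta H}$ whenever $\beta\to\infty$ with $L$.

For boxed plane partitions put $m_1=a+b$, $m_2=b+c$ and
\[
D=\{0<t<m_1,\ 0<x<m_2,\ -a<x-t<c\}.
\]
On $D$ the extreme functions are $g^-=\max(0,t-a,x-c)$ and $g^+=\min(t,x,b)$, so \eqref{nondeg} holds. Let $\lambda_\pm=(\sqrt{m_1}\pm\sqrt{m_2})^2$. Define $\lambda\in(\lambda_-,\lambda_+)$ and $\theta\in(0,\pi)$ by
\begin{equation}\label{lambda}
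\int_\lambda^{\lambda_+}\frac{\sqrt{(\lambda_+-y)(y-\lambda_-)}}{2\pi y}\,dy=b,\qquad
\lambda=m_1+m_2-2\sqrt{m_1m_2}\cos\theta .
\end{equation}
This is possible because the Marchenko--Pastur density in \eqref{lambda} has total mass $\min(m_1,m_2)>b$. Introduce coordinates $|u|\le\sqrt{m_1}$, $|v|\le\sqrt{m_2}$ by
\begin{equation}\label{uv}
t=\frac2\pi\int_{-\sqrt{m_1}}^u\sqrt{m_1-y^2}\,dy,\qquad
x=\frac2\pi\int_{-\sqrt{m_2}}^v\sqrt{m_2-y^2}\,dy,
\end{equation}
and set
\[
r_1=\sqrt{m_1-u^2},\qquad r_2=\sqrt{m_2-v^2},\qquad r_0=\sqrt{(\lambda-(u-v)^2)_+}\,.
\]

\begin{theorem}\label{Th_hex}
The curve
\[
u=\sqrt{m_1}\cos\phi,\qquad v=\sqrt{m_2}\cos(\phi-\theta),\qquad 0\le\phi<2\pi,
\]
is inscribed in the hexagon $D$. Inside this curve
\begin{equation}\label{shape}
\hh=\frac{t+x}2-\frac{a+c}4-\frac1{2\pi}\Bigl((u+v)\,r_0+(a-c)\arcsin\frac{u-v}{\sqrt\lambda}\Bigr).
\end{equation}
The slope of $\hh$ there is given by \eqref{angles}, where $\vartheta_i$ is the angle between the sides $r_0$ and $r_i$ of the triangle with sides $r_0,r_1,r_2$. In the six corners outside the curve, listed counterclockwise from the origin, $\hh$ equals
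\[
0,\quad x,\quad t-a,\quad b,\quad x-c,\quad t .
\]
\end{theorem}

{\bf Example.} For $a=b=c$, equation \eqref{lambda} becomes $\theta+\sin\theta=\pi/2$. The density of the costly lozenges at the center is $\sin(\theta/2)\approx0.404$. For the uniform measure it is $1/3$.

\section{Shuffling step}

Throughout this section we fix integers $1\le k<n$ and a number $q>0$.

\subsection{Positive planes}

For $\zeta\ne0$ let $\mathcal S_\zeta$ be the $n$-dimensional space of functions $f:\Z\to\R$ with $f(x-n)=\zeta f(x)$. Put $\zeta_0=(-1)^{k-1}q$. Given a subspace $V\subset\mathcal S_{\zeta_0}$ with basis $f_1,\dots,f_k$, write $[x_1,\dots,x_k]=\det[f_i(x_j)]$. Then
\begin{equation}\label{cyclic}
[x_k-n,x_1,\dots,x_{k-1}]=q\,[x_1,\dots,x_k].
\end{equation}
We call $V$ \emph{positive} if, for a suitable basis, all minors with $x_1<\dots<x_k<x_1+n$ are positive. Let $\mathcal G$ be the set of positive $V$.

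We think of a minor as a configuration of $k$ particles. Let $D_x=[x-k+1,\dots,x]$. For $0\le j\le k$, let $e_j(x)D_x$ be the minor obtained from $D_x$ by moving the lowest $j$ particles down by one. The functions $e_j$ are $n$-periodic, $e_0=1$, and $e_k(x)=D_{x-1}/D_x$. Define
\[
W(V)=\sum_{x=1}^n e_1(x).
\]

\subsection{Plane partition coordinates}

For $0\le i\le k$ and $0\le j\le n-k$, let $\tau_{i,j}D_0$ be the minor obtained from $D_0$ by moving the lowest $i$ particles down by $j$. Thus $\tau_{0,j}=\tau_{i,0}=1$. For $i,j\ge1$ put
\[
z_{i,j}=\frac{\tau_{i,j}}{\tau_{i-1,j-1}},\qquad\text{and let}\qquad \omega=\prod_{i,j}\frac{dz_{i,j}}{z_{i,j}} .
\]
Note that $z_{j,1}=e_j(0)$.

\begin{proposition}\label{Pr_coord}
\begin{enumerate}
\item The map $V\mapsto(z_{i,j})$ is a diffeomorphism of $\mathcal G$ onto $\R_{>0}^{k(n-k)}$. Every ratio of two positive minors is a subtraction-free rational function of $q$ and the $z_{i,j}$.
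\item Let $A$ be an invertible linear map of $\mathcal S_{\zeta_0}$. On the set where $V$ and $AV$ are both positive, the Jacobian of $V\mapsto AV$ with respect to $\omega$ is
\[
|\det A|^k\prod_{x=1}^n\bigl|D_x(V)/D_x(AV)\bigr|,
\]
where the minors of $AV$ are computed in the basis $Af_i$.
\item We have
\begin{equation}\label{W}
W=z_{1,1}+\sum_{i<k,\;j}\frac{z_{i+1,j}}{z_{i,j}}+\sum_{i,\;j<n-k}\frac{z_{i,j+1}}{z_{i,j}}+\frac q{z_{k,n-k}} .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Choose the basis whose values at $-k+1,\dots,0$ form the identity matrix. After a change of signs of its rows, the values at $-k,-k-1,\dots,-n+1$ form a $k\times(n-k)$ matrix $Y$ whose minors are the minors of $V$ in the window $(-n,0]$. By \eqref{cyclic}, $V$ is positive if and only if $Y$ is totally positive. Moreover, $\tau_{i,j}$ is the initial minor of $Y$ with lower right corner $(i,j)$. The initial minors give a bijection from totally positive matrices to arrays of positive numbers, and every minor is subtraction-free in them \cite{FZ}. This proves the first claim.

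The dependence of $\tau$ on $Y$ is triangular, with $\partial\tau_{i,j}/\partial Y_{i,j}=\tau_{i-1,j-1}$. So $\omega$ equals $\prod dY_{i,j}$ divided by the product of the $\tau_{i,j}$ with $i=k$ or $j=n-k$. Up to a constant, this product is $\prod_{x=1}^n D_x/D_0$. The fractional linear map induced by $A$ has Jacobian $|\det A|^k|D_0(V)/D_0(AV)|^n$ in the coordinates $Y$. The second claim follows.

Let $\tau^+_{i,j}$ be $\tau_{i,j}$ with its lowest particle moved down by one more step. Let $\tau^\circ_{i,j}$ be $\tau_{i,j}$ with its $(i+1)$st particle moved down by one. Set $\tau^+_{0,j}=\tau^\circ_{i,0}=0$. The three-term Pl\"ucker relations give
\[
\frac{\tau^+_{i,j}}{\tau_{i,j}}-\frac{\tau^+_{i-1,j}}{\tau_{i-1,j}}=\frac{z_{i,j+1}}{z_{i,j}},\qquad
\frac{\tau^\circ_{i,j}}{\tau_{i,j}}-\frac{\tau^\circ_{i,j-1}}{\tau_{i,j-1}}=\frac{z_{i+1,j}}{z_{i,j}} .
\]
Sum the first identity over $i$ and the second over $j$, and use \eqref{cyclic}. We get
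\[
e_1(-j)=\sum_i\frac{z_{i,j+1}}{z_{i,j}}\quad(0<j<n-k),\qquad
e_1(i)=\sum_j\frac{z_{i+1,j}}{z_{i,j}}\quad(0<i<k).
\]
The two remaining terms of $W$ are $e_1(0)=z_{1,1}$ and $e_1(k-n)=q/z_{k,n-k}$.
\end{proof}

Every variable $z_{i,j}$ lies on a chain of ratios in \eqref{W} that leads from $1$ to $q$. So $e^{-W}\omega$ has finite mass, and all $\log z_{i,j}$ are integrable with respect to it. Denote by $\nu$ the probability measure proportional to $e^{-W}\omega$.

\subsection{The step and its invariant measure}

Let $\partial f(x)=f(x-1)$. Given a positive $n$-periodic function $w$, put
\[
M=\partial+w,\qquad V'=MV .
\]
Primes will mark objects attached to $V'$, computed in the basis $Mf_i$. Expanding the determinant gives
\begin{equation}\label{LGV}
[y_1,\dots,y_k]'=\sum_{x_i\in\{y_i-1,\,y_i\}}[x_1,\dots,x_k]\prod_{i:\,x_i=y_i}w(y_i).
\end{equation}
The terms in which two particles coincide modulo $n$ vanish. So $M$ maps $\mathcal G$ to itself, and it is the transfer operator for $k$ non-intersecting paths on a cylinder in which flat steps have weights $w$. In particular,
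\begin{equation}\label{eta}
\eta_x:=\frac{D'_x}{D_x}=\sum_{j=0}^k e_j(x)\,w(x-k+j+1)\cdots w(x).
\end{equation}

\begin{theorem}\label{Th_shuffle}
Let $\alpha>0$. Suppose that $V$ has law $\nu$, and that $w(1),\dots,w(n)$ are independent of each other and of $V$, with density proportional to $w^{\alpha-1}e^{-w}$. Then $V'$ has law $\nu$.
\end{theorem}

\begin{proof}
We extend the step to an injective map $(V,w)\mapsto(V',w')$ which preserves the joint density.

\emph{Refactorization.} The operator
\[
P=\sum_{j=0}^k(-1)^je_j\,\partial^{k-j}
\]
annihilates $V$, as one sees by expanding a determinant with a repeated row. The operator $P'M$ has order $k+1$, has leading coefficient one, and also annihilates $V$. Divide it by $P$ on the right. The remainder has order less than $k$ and annihilates $V$, so it vanishes because $D_x\neq0$. Thus
\begin{equation}\label{refactor}
P'M=M'P,\qquad M'=\partial+w',
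\end{equation}
for a periodic function $w'$. The coefficients of $\partial^k$ and $\partial^0$ in \eqref{refactor} give
\[
w'(x)+e_1'(x)=w(x-k)+e_1(x-1),\qquad w'(x)=w(x)\,\eta_{x-1}/\eta_x .
\]
Hence $w'>0$, and over a period
\begin{equation}\label{conserved}
W(V')+\sum w'(x)=W(V)+\sum w(x),\qquad \prod w'(x)=\prod w(x).
\end{equation}

\emph{Change of $V$.} Put $\zeta=(-1)^n\prod w(x)$. On $\mathcal S_{\zeta_0}$ we have $|\det M|=|\zeta-\zeta_0|$. We discard the null set where $\zeta=\zeta_0$. By Proposition \ref{Pr_coord}, the map $(V,w)\mapsto(V',w)$ is injective and has Jacobian
\[
\mathcal J=|\zeta-\zeta_0|^k\prod_{x=1}^n\eta_x^{-1}
\]
with respect to $\omega\cdot\prod d\log w(x)$.

\emph{Change of $w$.} Now fix $V'$ and $\zeta$. Stars will denote formal adjoints. Let $g'$ span the kernel of $M'^*=\partial^{-1}+w'$, and put $g=P'^*g'$. The adjoint of \eqref{refactor} shows that $M^*g=0$. We claim that
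\begin{equation}\label{ratio}
g(x)=(-1)^k\eta_{x-1}\,g'(x).
\end{equation}
Let $\psi$ span the kernel of $M$, so that $\psi(x-1)=-w(x)\psi(x)$. By \eqref{eta}, the function $\psi'=P\psi$ equals $(-1)^k\eta\psi$, and $M'\psi'=0$. Let $\psi_0=\psi\mathbf 1_{(-\infty,x)}$. Then $M\psi_0=\psi(x-1)\delta_x$, and $P\psi_0$ differs from $\psi'\mathbf 1_{(-\infty,x)}$ by a finitely supported function. Apply both sides of \eqref{refactor} to $\psi_0$ and pair them with $g'$. The result is $\psi(x-1)g(x)=\psi'(x-1)g'(x)$, which is \eqref{ratio}.

Since $w(x)=-g(x+1)/g(x)$, the weights $w$ correspond to the line through $g$, and $w'$ corresponds in the same way to the line through $g'$. Both lines lie in the space dual to $\mathcal S_\zeta$. So $w$ is obtained from $w'$ by the projective map induced by the transpose of $P'|_{\mathcal S_\zeta}$.

The determinant of $P'|_{\mathcal S_\zeta}$ is a polynomial in $\zeta$ of degree $k$ with leading coefficient $\pm1$. Indeed, $\zeta$ enters only $k$ rows of the matrix, linearly, and the coefficient of $\zeta^k$ is a product of two triangular determinants whose diagonals come from $\partial^k$. At $\zeta=\zeta_0$ the operator has a $k$-dimensional kernel. So the determinant is $\pm(\zeta-\zeta_0)^k$.

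In logarithmic coordinates, the Jacobian of a projective map $g'\mapsto g$ is the absolute value of its determinant times $\prod|g'(x)/g(x)|$. By \eqref{ratio}, this equals $\mathcal J$. Therefore $(V',w)\mapsto(V',w')$ is injective and has Jacobian $\mathcal J^{-1}$.

\emph{Conclusion.} The map $(V,w)\mapsto(V',w')$ is injective and preserves $\omega\cdot\prod d\log w(x)$. By \eqref{conserved} it also preserves the density
\[
e^{-W(V)-\sum w(x)}\prod w(x)^\alpha .
\]
So the law of $(V',w')$ is the restriction of the law of $(V,w)$ to the image of this map. Both are probability measures, so they are equal.
\end{proof}

\section{Paths on a cylinder}

\subsection{Exact formula for the energy}

Consider $k$ non-intersecting paths of length $T$ on the cylinder $\Z\times\Z/n\Z$, with free endpoints. Flat steps have independent exponential costs $\xi(t,x)$, and every up step costs $B>0$. Let $\mathcal M_T$ be the least total cost.

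Let $(\pi_{i,j})$ be a uniformly random \emph{real boxed plane partition}: a $k\times(n-k)$ array with entries in $[0,1]$ which increase in both indices. Put $\pi_{0,1}=0$.

\begin{theorem}\label{Th_cyl}
Let $\xi_1,\dots,\xi_k$ be independent exponential variables of mean one, independent of $\pi$. Then
\[
\gamma(k,n,B):=\lim_{T\to\infty}\frac{\E\,\mathcal M_T}T
=\E\min_{0\le j\le k}\bigl(Bn\,\pi_{j,1}+\xi_1+\dots+\xi_{k-j}\bigr).
\]
\end{theorem}

\begin{proof}
Fix $\alpha\in(0,1)$ and put $q=e^{-Bn/\alpha}$. Let $G(t,x)$ be independent Gamma variables of shape $\alpha+1$. Then the weights
\[
w_t(x)=G(t,x)\,e^{-\xi(t,x)/\alpha}
\]
are Gamma of shape $\alpha$. Start from an independent $V_0$ with law $\nu$, and apply $T$ steps with these weights. By Theorem \ref{Th_shuffle},
\[
\E\log\frac{D_0(V_T)}{D_0(V_0)}=T\,\E\log\eta_0 .
\]

By \eqref{LGV}, $D_0(V_T)$ is a sum over at most $2^{kT}$ families of paths that end at $\{-k+1,\dots,0\}$. Each term is the product of the weights of the flat steps and a minor of $V_0$. For a family with $N$ up steps, \eqref{cyclic} shows that this minor is $q^{N/n+O(1)}$ times a minor in the window $(-n,0]$. Here and below $O(1)$ is bounded in $T$. The logarithms of the minors in the window, divided by $D_0(V_0)$, are integrable by Proposition \ref{Pr_coord}. Any configuration can be led to the prescribed one in $2n$ steps, so prescribing the endpoints changes $\E\mathcal M_T$ by $O(1)$. Comparing the sum with its largest term, we obtain
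\[
\bigl|\E\,\mathcal M_T+\alpha T\,\E\log\eta_0\bigr|\le C\alpha T+O(1),
\]
where $C$ depends only on $n$.

It remains to let $\alpha\to0$. Put $y_{i,j}=-\alpha\log z_{i,j}$ and $y_{0,1}=0$. By \eqref{eta}, $-\alpha\,\E\log\eta_0$ differs by $O(\alpha)$ from
\[
\E\min_j\,(y_{j,1}+\xi_1+\dots+\xi_{k-j}).
\]
By \eqref{W}, the density of $y$ is proportional to $\exp(-\sum_d e^{-d/\alpha})$, where $d$ runs over the differences
\[
y_{1,1},\qquad y_{i+1,j}-y_{i,j},\qquad y_{i,j+1}-y_{i,j},\qquad Bn-y_{k,n-k}.
\]
This function converges almost everywhere to the indicator that all $d\ge0$. It is bounded by $\exp(-\sum_d d_-)$, which decays exponentially. So $y$ converges to $Bn\,\pi$ in law and with all moments.
\end{proof}

{\bf Remark.} The step is subtraction-free, so it becomes piecewise linear in the variables $y$ as $\alpha\to0$. The limit is the shuffling of real boxed plane partitions described in the Introduction.

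\subsection{Wide cylinders}

\begin{proposition}\label{Pr_wide}
Fix a rational $\rho\in(0,1)$, and let $n\to\infty$ with $k=\rho n$. Then
\[
\frac{\gamma(k,n,B)}n\longrightarrow\min_{0\le p\le\rho}\bigl(\sigma(p,1-\rho)+Bp\bigr).
\]
\end{proposition}

\begin{proof}
We use two known facts about a Haar distributed projection of rank $k$ in $\mathbb C^n$.

First, the eigenvalues of its principal corners form a uniformly random Gelfand--Tsetlin pattern with top row $(1^k,0^{n-k})$ \cite{Ba}. The entries of this pattern that are not forced to be $0$ or $1$ form the array $\pi$. For $l\le k$, the smallest eigenvalue of the $l\times l$ corner is $\pi_{k-l+1,1}$.

Second, if $l/n\to p\in(0,\rho)$, then this eigenvalue converges in probability to the lower edge of the Wachter law \cite{Wa}, \cite{CM}, which is
\[
\bigl(\sqrt{\rho(1-p)}-\sqrt{p(1-\rho)}\bigr)^2=\sigma(p,1-\rho).
\]

The entries $\pi_{j,1}$ are bounded and monotone in $j$, and the limit is continuous in $p$ and vanishes at $p=\rho$. So Theorem \ref{Th_cyl} and the law of large numbers give
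\[
\gamma/n\to\min_p\,\bigl(B\sigma(p,1-\rho)+p\bigr)=B\,\Phi(1/B),
\]
where $\Phi(B)$ denotes the minimum in the statement.

It remains to check that $B\,\Phi(1/B)=\Phi(B)$. By \eqref{angles},
\[
\sigma+Bp_1=\tfrac12\bigl(1+B+\operatorname{Re}\,[e^{i\vartheta_1}(e^{i\vartheta_2}-B)]\bigr).
\]
The argument of $e^{i\vartheta_2}-B$ lies in $(\vartheta_2,\pi)$. Minimizing over $\vartheta_1\in[0,\pi-\vartheta_2]$ therefore gives
\[
\Phi(B)=\tfrac12\bigl(1+B-|e^{i\vartheta_2}-B|\bigr),
\]
which has the required symmetry.
\end{proof}

\section{Variational principle}

\subsection{Surface tension}

For $p\in\mathcal T$ let $\ell_p$ be the linear function with gradient $p$. Let $\mu_R(p)$ be the least energy in $\{1,\dots,R\}^2$ of a real admissible function equal to $\ell_p$ outside $\{2,\dots,R-1\}^2$. Minimizers in disjoint squares can be glued together, so by subadditivity the limit
\[
s(p)=\lim_{R\to\infty}R^{-2}\,\E\mu_R(p)
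\]
exists. It satisfies $0\le s(p)\le1-p_1-p_2$, and it is convex because the energy is affine in $h$. We keep the values of $s$ in the interior of $\mathcal T$ and redefine it on the boundary by radial limits. The result is a continuous convex function on $\mathcal T$ \cite[Theorems 7.5 and 10.2]{Ro}.

Every cost enters the energy with a coefficient in $[0,1]$. So the Efron--Stein inequality gives $\operatorname{Var}\mu_R(p)\le CR^2$. By the Borel--Cantelli lemma, the following two statements hold almost surely for every square $Q$ with rational corners and every rational $p$ in the interior of $\mathcal T$:
\begin{itemize}
\item the corresponding minimum in $LQ$ is $(s(p)|Q|+o(1))L^2$;
\item the sum of all costs in $LQ$ is $(|Q|+o(1))L^2$.
\end{itemize}
From now on we work on this event.

\begin{lemma}\label{L_lower}
Let $A$ be a bounded open set, and let $h_L$ be admissible functions. If $L^{-1}h_L(L\,\cdot)\to f$ uniformly on $A$ along a subsequence, then along this subsequence
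\[
\liminf L^{-2}H_{LA}(h_L)\ge\int_A s(\nabla f).
\]
\end{lemma}

\begin{proof}
Let $Q\subset A$ be a rational square of side $r$ on which $|f-\ell|\le\varepsilon r$, where $\ell$ is affine with rational slope $p\in\mathcal T$. Let $\chi$ be a cutoff which vanishes near and outside $\partial Q$, equals one on $Q$ except for a layer of width $\sqrt\varepsilon\,r$, and has gradient $O(1/(\sqrt\varepsilon\,r))$. Transfer $\ell$ and $\chi$ to the scale $L$.

For large $L$, the increments of $\ell+\chi(h_L-\ell)$ are within $O(\sqrt\varepsilon)$ of convex combinations of the increments of $\ell$ and $h_L$. Put $p^*=(1/3,1/3)$. For a suitable rational $\kappa=O(\sqrt\varepsilon)$, the function
\[
(1-\kappa)\bigl(\ell+\chi(h_L-\ell)\bigr)+\kappa\,\ell_{p^*}
\]
is admissible. Near $\partial(LQ)$ it is affine with slope $(1-\kappa)p+\kappa p^*$. Its energy in $LQ$ is at most $H_{LQ}(h_L)+O(\sqrt\varepsilon)\,r^2L^2$. Since $s$ is uniformly continuous,
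\[
\liminf L^{-2}H_{LQ}(h_L)\ge\bigl(s(p)-\delta(\varepsilon)\bigr)|Q|,
\]
where $\delta(\varepsilon)\to0$ as $\varepsilon\to0$, uniformly in $p$ and $Q$.

By the theorems of Rademacher, Lebesgue and Vitali, all of $A$ except a set of measure $\varepsilon$ is covered by finitely many disjoint squares of this kind, on each of which the average of $s(\nabla f)$ is within $\varepsilon$ of $s(p)$. All terms of the energy are nonnegative, so we may sum over these squares and let $\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{Pr_ident}
We have $s=\sigma$ on $\mathcal T$.
\end{proposition}

\begin{proof}
Fix a rational $\rho\in(0,1)$ and $B>0$, and let $k=\rho n$. Families of $k$ paths on the cylinder correspond to height functions with $h(t,x+n)=h(t,x)+n-k$. Cut the cylinder into blocks of size $n\times n$.

For $0<p<\rho$, place a minimizer with slope $(p,1-\rho)$ in every block and round the result. This gives
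\[
\gamma(k,n,B)/n\le n^{-2}\,\E\mu_n(p,1-\rho)+Bp .
\]

Conversely, let $\mathcal N_n$ be the least cost in one block with free endpoints. Then $\gamma(k,n,B)/n\ge n^{-2}\,\E\mathcal N_n$. After subtraction of constants, the rescaled minimizers have uniformly convergent subsequences. For any limit $f$, the average of $\partial_xf$ over the unit square is $1-\rho$. If $p$ is the average of $\partial_tf$, the number of up steps is $(p+o(1))n^2$. So Lemma \ref{L_lower} and Jensen's inequality give, almost surely,
\[
\liminf n^{-2}\mathcal N_n\ge\min_p\,\bigl(s(p,1-\rho)+Bp\bigr).
\]
Fatou's lemma gives the same bound for the expectations. Together with Proposition \ref{Pr_wide}, the two bounds yield
\[
\min_{0\le p\le\rho}\bigl(s(p,1-\rho)+Bp\bigr)=\min_{0\le p\le\rho}\bigl(\sigma(p,1-\rho)+Bp\bigr)\qquad\text{for all }B>0 .
\]

As functions of $p$, both $s$ and $\sigma$ are continuous, convex and nonnegative, and both vanish at $p=\rho$. So they are nonincreasing, and are determined by these Legendre transforms. Hence $s=\sigma$ whenever $p_2\in(0,1)$ is rational, and everywhere by continuity.
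\end{proof}

\subsection{Uniqueness of the minimizer}

\begin{proposition}\label{Pr_unique}
The functional $\int_D\sigma(\nabla f)$ has exactly one minimizer in $\mathcal A$.
\end{proposition}

\begin{proof}
Existence follows from compactness and convexity.

We first construct a function $f_*\in\mathcal A$ whose gradient lies in the interior of $\mathcal T$ almost everywhere in $D$. By \eqref{nondeg}, for every point of $D$ there is a constant $C$ such that the function $\max(g^-,\min(\ell_{p^*}+C,g^+))\in\mathcal A$ has slope $p^*$ near that point. Countably many such neighborhoods cover $D$. Let $f_*$ be a convex combination of the corresponding functions with positive coefficients.

Let $f$ be a minimizer. By convexity, the quotients
\[
\kappa^{-1}\Bigl(\sigma\bigl((1-\kappa)\nabla f+\kappa\nabla f_*\bigr)-\sigma(\nabla f)\Bigr)
\]
are at most one, and they decrease as $\kappa\downarrow0$. Their integrals are nonnegative. The function $\sigma$ is a polynomial plus $-2\sqrt{p_1(1-p_1)p_2(1-p_2)}$. So the quotients tend to $-\infty$ wherever $\nabla f$ lies in the relative interior of one of the sides $p_1=0$, $p_2=0$ of $\mathcal T$. Hence this happens only on a null set.

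If $f_1$ and $f_2$ are minimizers, so is their average, and almost everywhere $\sigma$ is affine on the segment between their gradients. Where the gradients differ, this segment lies in a side of $\mathcal T$, by strict convexity. By the previous paragraph, applied to the average, that side is almost everywhere $p_1+p_2=1$. Thus $(\partial_t+\partial_x)(f_1-f_2)=0$ almost everywhere. Since $f_1=f_2$ outside $D$, they are equal.
\end{proof}

\subsection{Convergence of ground states}

\begin{proof}[Proof of Theorem \ref{Th_var}]
Rescaled tilings of $LD$ have uniformly convergent subsequences, with limits in $\mathcal A$. In view of Lemma \ref{L_lower} and Propositions \ref{Pr_ident} and \ref{Pr_unique}, it is enough to construct tilings with energy at most $(\int_D\sigma(\nabla\hh)+o(1))L^2$.

Fix $\kappa>0$ and put $f=(1-\kappa)\hh+\kappa(g^-+g^+)/2$. Then $g^-<f<g^+$ in $D$, and
\[
\int_D\sigma(\nabla f)\le\int_D\sigma(\nabla\hh)+\kappa|D| .
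\]
Choose a closed polygon $K\subset D$ with $|D\setminus K|<\kappa$. Mollify $f$, mix it with a small multiple of $\ell_{p^*}$, and interpolate on a fine triangulation. This gives a piecewise affine admissible function $\tilde f$, whose slopes are rational and lie in the interior of $\mathcal T$, such that
\[
g^-<\tilde f<g^+\ \text{ on }K,\qquad \int_D\sigma(\nabla\tilde f)\le\int_D\sigma(\nabla f)+\kappa .
\]

Cover $K$, up to area $\kappa$, by disjoint small rational squares on which $\tilde f$ is affine. In the dilation of each square, replace $L\tilde f(\cdot/L)$ by the minimizer with the same affine boundary values. Call the resulting admissible function $\tilde h_L$. If the squares are small enough, then on $K$ its rescaling stays between $g^-$ and $g^+$, with a margin that does not depend on $L$.

Let $g_L^\pm$ be the extreme tilings of $LD$. With $d(t,x)=\max(0,t,x)$ we have
\[
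g^+(z)=\min_{y\notin D}\,\bigl(g(y)+d(z-y)\bigr),
\]
and $g_L^+$ is given by the same formula with lattice points $y\notin LD$. So $g_L^+\ge Lg^+(\cdot/L)-o(L)$ on $LD$, and similarly $g_L^-\le Lg^-(\cdot/L)+o(L)$. Therefore the function
\[
\max\bigl(g_L^-,\min(\tilde h_L,g_L^+)\bigr)
\]
equals $g_L$ outside $LD$ and, for large $L$, equals $\tilde h_L$ on $LK$. Its energy is at most $(\int_D\sigma(\nabla\hh)+O(\kappa)+o(1))L^2$. Round it to a tiling and let $\kappa\to0$.
\end{proof}

\section{Limit shape in the hexagon}

We exhibit a divergence-free field which certifies that the function of Theorem \ref{Th_hex} is the minimizer.

\begin{lemma}\label{L_triangle}
Let $r_1,r_2>0$ and $r_0\ge0$. The function
\[
\sigma(p)+\frac{r_0}{r_2}\,p_1+\frac{r_0}{r_1}\,p_2
\]
attains its minimum over $\mathcal T$ at the following points:
\begin{itemize}
\item at the slope described in Theorem \ref{Th_hex}, if $r_0,r_1,r_2$ are the sides of a triangle;
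\item at $(0,0)$ if $r_0\ge r_1+r_2$, at $(0,1)$ if $r_1\ge r_0+r_2$, and at $(1,0)$ if $r_2\ge r_0+r_1$;
\item at every point with $p_1+p_2=1$, if $r_0=0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{angles}, the function equals a constant plus
\[
\frac1{4r_1r_2}\,\bigl|r_0-r_1e^{i\vartheta_1}-r_2e^{-i\vartheta_2}\bigr|^2 .
\]
At the listed points the modulus is either zero or equal to its lower bound from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_hex}]
\emph{The curve.} In the coordinates $(u,v)$ consider the hexagon
\[
D'=\{|u|<\sqrt{m_1},\ |v|<\sqrt{m_2},\ |u-v|<\sqrt\lambda\}.
\]
With $\tilde u=u/\sqrt{m_1}$ and $\tilde v=v/\sqrt{m_2}$, Heron's expression on $D'$ is
\[
2\sum_{i<j}r_i^2r_j^2-\sum_i r_i^4
=4m_1m_2\bigl(\sin^2\theta-\tilde u^2-\tilde v^2+2\tilde u\tilde v\cos\theta\bigr).
\]
So $r_0,r_1,r_2$ form a nondegenerate triangle exactly inside the ellipse of the theorem, and this ellipse is inscribed in $D'$. In each of the six corners of $D'$ outside the ellipse, one of the $r_i$ exceeds the sum of the other two. It is the one that does not vanish at the vertex of that corner.

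The map \eqref{uv} sends four sides of $D'$ into the lines $t=0$, $t=m_1$, $x=0$, $x=m_2$. Along the side $u-v=\sqrt\lambda$ we have
\[
\frac{d(t-x)}{du}=\frac2\pi(r_1-r_2),\qquad r_1^2-r_2^2=m_1-m_2-\sqrt\lambda\,(u+v).
\]
So $t-x$ has a strict maximum $\varphi(\lambda)$ on this side. It is attained where $r_1=r_2$, which is the point of tangency with the ellipse. At that point
\[
r_1^2=r_2^2=\frac{(\lambda_+-\lambda)(\lambda-\lambda_-)}{4\lambda}.
\]
Now regard $\lambda$ as a variable. Differentiating the maximum gives $\varphi'(\lambda)=r_2/(\pi\sqrt\lambda)$, which is the density in \eqref{lambda}. Also $\varphi(\lambda_+)=m_1$. Hence $\varphi(\lambda)=m_1-b=a$.

By central symmetry, the maximum of $x-t$ on the opposite side is $c$. So the image of $D'$ lies in $D$, and the image of the ellipse touches all six sides of $D$. The rest of $D$ consists of four slivers along the two diagonal sides, on which $r_0=0$.

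\emph{The height function.} Define a slope field $p$ on $D'$ by Lemma \ref{L_triangle}. Extend it to the slivers so that it is constant on each of the six corners of $D$. Counterclockwise from the origin, its values on the corners are $(0,0)$, $(0,1)$, $(1,0)$, $(0,0)$, $(0,1)$, $(1,0)$. The field is continuous in $D$.

We have $dt=\frac2\pi r_1\,du$ and $dx=\frac2\pi r_2\,dv$. Inside the curve, the law of cosines gives
\begin{align*}
\cos\vartheta_1\,dt+\cos\vartheta_2\,dx
&=\frac1\pi\Bigl(r_0\,d(u+v)+\frac{r_1^2-r_2^2}{r_0}\,d(u-v)\Bigr)\\
&=\frac1\pi\,d\Bigl((u+v)\,r_0+(a-c)\arcsin\frac{u-v}{\sqrt\lambda}\Bigr).
\end{align*}
Thus the continuous form $p_1\,dt+p_2\,dx$ is closed on both sides of the curve, and so it is exact on $D$. Let $f_0$ be its primitive that vanishes on the corner at the origin. It is Lipschitz, and it is affine on every corner.

Neighboring corners meet at a point of the corresponding side of $D$. Going around the hexagon, we find that $f_0$ equals $0$, $x$, $t-a$, $b$, $x-c$, $t$ on the six corners. So $f_0=g$ on $\partial D$, and $f_0\in\mathcal A$. Inside the curve $f_0$ agrees with \eqref{shape} up to a constant. This constant is zero, because at the point of tangency with the side $t-x=a$ both functions equal $x$.

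\emph{Minimality.} Put $J=(r_0/r_2,\ r_0/r_1)$. This field is integrable on $D$. By Lemma \ref{L_triangle}, every $f\in\mathcal A$ satisfies
\[
\sigma(\nabla f)\ge\sigma(\nabla f_0)-J\cdot\nabla(f-f_0)
\]
almost everywhere in $D$, including the slivers. The difference $f-f_0$ is Lipschitz and vanishes outside $D$. Since $r_0$ depends only on $u-v$,
\[
\int_D J\cdot\nabla(f-f_0)\,dt\,dx=\frac2\pi\int r_0\,(\partial_u+\partial_v)(f-f_0)\,du\,dv=0 .
\]
Hence $f_0$ is a minimizer, and $f_0=\hh$ by Proposition \ref{Pr_unique}.
\end{proof}

\end{document}
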